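\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\numberwithin{equation}{section}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bd}{\mathbb{D}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\prt}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\di}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}

\title[Similarity and the two weight Cauchy transform]
{Finite rank perturbations of normal operators, similarity, and the two weight Cauchy transform}
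\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Linear resolvent growth decides whether a contraction with finite defects is similar to a normal operator, but it fails to do so for general rank one perturbations of a unitary operator. We give necessary and sufficient tests for two classes of finite rank perturbations of an \emph{arbitrary} normal operator: triangular ones, and those with a complete system of eigenvectors. Nothing is assumed about the norm, the powers, or the shape of the spectrum.

The tests come from a solution of the two weight problem for the Cauchy transform in the plane. For two compactly supported measures without common atoms, this transform is bounded if and only if the Poisson $A_2$ condition and the two testing conditions on squares hold. A version with testing on reproducing kernels holds for matrix measures. The proof uses Green's formula in $\br^4$.
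\end{abstract}

\section*{Introduction}

By Wermer's theorem \cite{we}, unconditional convergence of the spectral expansions of a Hilbert space operator amounts to its similarity to a normal operator. One would like to read this property off a small family of computable quantities.

The model result is due to Benamara and Nikolski \cite{bn}. A contraction $T$ with finite defects, whose spectrum is not the whole closed disk, is similar to a normal operator exactly when
$$
\sup_{\la\notin\sigma(T)}\|(T-\la)^{-1}\|\cdot\di(\la,\sigma(T))<\infty. \eqno{\mathrm{(LRG)}}
$$
Kupin extended this to contractions with a uniform trace bound \cite{ku1}, and then to operators similar to contractions \cite{ku2}. At the end of \cite{ku2} he asked which tests, and which methods, apply to wider classes. The condition (LRG) itself is not enough: Nikolski and Treil \cite{ntr} found a rank one perturbation of a unitary operator that satisfies it and is not similar to a normal operator. Their example comes from the two weight problem for the Hilbert transform. Integral tests of Naboko's type \cite{na,dey} do apply to non-contractions, but they require the spectrum to lie on a smooth curve, and they must be checked on every vector.

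We consider finite rank perturbations of normal operators with arbitrary spectra. Our test vectors are regularized resolvents applied to the ranges of the perturbation and its adjoint. For $q=(\la,\ep)$, $\la\in\bc$, $\ep>0$, put
$$
p_q(z)=\frac1{|z-\la|^2+\ep^2},\qquad
k_q^0=\ep p_q,\quad k_q^1=(\bar z-\bar\la)p_q,\quad k_q^2=(z-\la)p_q .
$$
Let $N$ and $M$ be bounded normal operators on $\ch_1$ and $\ch_2$, with spectral measures $E_N$ and $E_M$, and let $K:\ch_1\to\ch_2$ have finite rank. For $\rho>0$, set
$$
X_\rho=\iint\frac{\bar z-\bar w}{|z-w|^2+\rho^2}\,dE_M(w)\,K\,dE_N(z).
$$
Denote by $\cc$ the least constant such that, for all $\rho$, $q$ and $i=0,1,2$,
$$
\begin{aligned}
\|X_\rho k_q^i(N)f\|&\le\cc\,\|p_q(N)^{1/2}f\|, && f\in\ran K^*,\\
\|X_\rho^* k_q^i(M)g\|&\le\cc\,\|p_q(M)^{1/2}g\|, && g\in\ran K.
\end{aligned}\eqno{\mathrm{(RK)}}
$$

\begin{theorem}\label{th1}
The following assertions are equivalent:
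\begin{itemize}
\item[\it i)] $T=\begin{bmatrix}M&K\\0&N\end{bmatrix}$ is similar to a normal operator;
\item[\it ii)] the equation $XN-MX=K$ has a bounded solution;
\item[\it iii)] $\cc<\infty$, and $E_M(\{z\})KE_N(\{z\})=0$ for every $z\in\bc$.
\end{itemize}
If they hold, the least norm of a solution lies between $\cc/2$ and $C_d\,\cc$, where $C_d$ depends only on $d=\rk K$.
\end{theorem}

Now let $T=N+K$, where $N$ is normal and $K$ is any finite rank operator on the same space. Let $\{\psi_j\}$ be a bounded sequence of eigenvectors of $T$ with distinct eigenvalues $\la_j$. We say that it has the (RK) property if $\sum_j\|K\psi_j\|^2<\infty$ and there is $C$ such that
$$
\begin{aligned}
\sum_j|(k_q^i(N)g,\psi_j)|^2&\le C\,(p_q(N)g,g),\\
\limsup_{n\to\infty}\Big\|\sum_{j\le n}k_q^i(\la_j)(f,\psi_j)\psi_j\Big\|^2&\le C\sum_jp_q(\la_j)|(f,\psi_j)|^2
\end{aligned}
$$
for all $q$, $i$, $g\in\ran K$ and $f\in\ran K^*$.

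\begin{theorem}\label{th2}
Suppose that $\{\psi_j\}$ is complete and has a bounded biorthogonal sequence $\{\psi_j'\}$. Then $T$ is similar to a normal operator if and only if $\{\psi_j\}$ and $\{\psi'_j\}$ have the {\rm(RK)} property for $N+K$ and $N^*+K^*$, respectively.
\end{theorem}

In the spectral representations of $N$ and $M$, the operator $X_\rho$ is a truncated Cauchy transform between the $L^2$ spaces of two matrix measures. For scalar measures, the kernels $k^i_q$ can be replaced by indicators of squares. By a square we mean a half-open square with sides parallel to the axes.

\begin{theorem}\label{th3}
Let $\sigma$ and $\omega$ be finite positive compactly supported measures on $\bc$ without common atoms, and let $X_\rho:L^2(\sigma)\to L^2(\omega)$ have the kernel $(\bar z-\bar w)/(|z-w|^2+\rho^2)$. Then $\sup_\rho\|X_\rho\|$ is comparable, with absolute constants, to the least $\mathcal T$ such that
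\begin{gather*}
\ep^2\int p_q\,d\sigma\int p_q\,d\omega\le\mathcal T^2,\\
\int_Q|X_\rho\mathbf 1_Q|^2d\omega\le\mathcal T^2\sigma(Q),\qquad
\int_Q|X^*_\rho\mathbf 1_Q|^2d\sigma\le\mathcal T^2\omega(Q)
\end{gather*}
for all $q$, all $\rho>0$ and all squares $Q$.
\end{theorem}

For $\sigma=\omega$, this is the $T1$ theorem of Nazarov, Treil and Volberg \cite{ntv} and Tolsa \cite{to}. For two measures on a line, it is the conjecture of Nazarov, Treil and Volberg (see \cite{vo}), proved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{lssu} and Lacey \cite{la}. Hyt\"onen \cite{hy} then allowed common atoms. In the plane, theorems of this type are known when one measure lives on a line or a circle \cite{lssuw} or on a smooth curve \cite{ssu2}, and under additional energy conditions \cite{ssu1}. For matrix measures, testing criteria are known for well localized dyadic operators \cite{bctw}. To our knowledge, the case of two arbitrary planar measures has been open, both for scalar and for matrix measures.

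A few words about the method. The function $p_q(z)$ is the Newton kernel of $\br^4=\bc\times\bc$, with pole at $(z,0)$. We average a vector by dividing its Newton potential by the potential of the spectral measure. An exact differential identity (Lemma \ref{lid}) writes the Cauchy transform in terms of these averages, as two paraproducts and a form in their gradients with bounded coefficients. This identity is the main new ingredient, and it makes stopping times and energy conditions unnecessary. The splitting into paraproducts is the usual scheme of $T1$ theorems. Green's formula was used to prove a reproducing kernel thesis for Hankel operators by Treil \cite{tr}. We estimate the paraproducts by adapting the matrix Carleson embedding theorem of Culiuc and Treil \cite{ct}.

Section \ref{s1} fixes the notation, and Section \ref{s2} contains auxiliary estimates. In Section \ref{s3} we construct a bounded solution of $XN-MX=K$. The three theorems are proved in Section \ref{s4}, which ends with a corollary and some questions. Two algebraic identities are checked in the Appendix.

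\section{Preliminaries}\label{s1}

\subsection{}\label{s11}
We assume $K\ne0$ and write $K=AB^*$, where $A:\bc^d\to\ch_2$ and $B:\bc^d\to\ch_1$ are injective. The variable $z$ always refers to $N$, and $w$ refers to $M$. We put
$$
\xi=z-\la,\qquad\eta=w-\la,\qquad\ga=z-w.
$$
The letter $C$ denotes absolute constants, and $C_d$ denotes constants depending only on $d$.

The maps $Y\mapsto E_M(c')YE_N(c)$ define a spectral measure on $\bc^2$, acting on the Hilbert--Schmidt class \cite{bs}. Let $\mu$ be its scalar measure at the vector $K$. For $F\in L^2(\mu)$, write
$$
F[K]=\iint F(z,w)\,dE_M(w)\,K\,dE_N(z),\qquad \langle F\rangle=A^*F[K]B.
$$
Then $\|F[K]\|_2=\|F\|_{L^2(\mu)}$. Multiplying $F$ by bounded functions $s(w)$ and $t(z)$ turns $F[K]$ into $s(M)F[K]t(N)$. The measure $\mu$ is a finite linear combination of product measures. Hence $\mu\{\ga=0\}=0$ if and only if
\begin{equation}\label{ed}
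E_M(\{z\})KE_N(\{z\})=0\quad\text{for all }z.
\end{equation}

Assume \eqref{ed}. A \emph{regularization} is a sequence of Borel functions $r_n(z,w)$ such that $0\le r_n\le1$, $r_n\to1$ $\mu$-a.e., and $r_n/\ga\in L^2(\mu)$. We put $Y_n=(r_n/\ga)[K]$ and note that $r_n[K]\to K$ in norm. The choice $r_n=|\ga|^2/(|\ga|^2+n^{-2})$ gives $Y_n=X_{1/n}$.

\subsection{}\label{s12}
Given a finite Borel partition of $\sigma(N)\cup\sigma(M)$ into cells $c$ of diameter at most $t$, set $\cp Y=\sum_cE_M(c)YE_N(c)$. Then
\begin{equation}\label{ep}
\|\cp Y\|=\max_c\|E_M(c)YE_N(c)\|,\qquad
\|\cp (F[K])\|_2\le\|F\mathbf 1_{\{|\ga|\le t\}}\|_{L^2(\mu)}.
\end{equation}

We use two classical results. The Fuglede--Putnam theorem says that a bounded operator intertwining two normal operators also intertwines their adjoints and their spectral measures. Muckenhoupt's inequality \cite{mu} (see \cite{hy} for general measures) says that, for positive measures $\alpha,\beta$ on $(0,\infty)$ and $F\ge0$,
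\begin{equation}\label{eh}
\int\Big(\int_{(0,s]}F\,d\alpha\Big)^2d\beta(s)\le
C\sup_{t>0}\big(\alpha((0,t])\,\beta([t,\infty))\big)\int F^2d\alpha.
\end{equation}

\subsection{}\label{s13}
We regard functions of $q=(\la,\ep)$ as functions of $(\la,\zeta)\in\br^4$ with $\ep=|\zeta|$. They are defined on $\Omega=\{\ep>0\}$. Lebesgue measure on $\br^4$ is denoted by $dq$; on such functions it acts as $2\pi\ep\,d\ep\,d\la$, where $d\la$ is area. With $\prt=\prt/\prt\la$ and $\dbar=\prt/\prt\bar\la$, we have
$$
\Delta F=4\prt\dbar F+\ep^{-1}(\ep F_\ep)_\ep,\qquad
\nabla F\cdot\nabla G=F_\ep G_\ep+2\,\prt F\,\dbar G+2\,\dbar F\,\prt G.
$$
The dot product is bilinear and keeps the order of matrix factors. For a vector field $J=J^0\prt_\ep+J^1\prt+J^2\dbar$,
$$
\nabla F\cdot J=F_\ep J^0+\prt F\,J^1+\dbar F\,J^2,\qquad
\dv J=\ep^{-1}(\ep J^0)_\ep+\prt J^1+\dbar J^2.
$$

Write $p=p_q(z)$ and $\varphi=\varphi_q(z)=k_q^1(z)$. In the variable $q$, the function $p$ is harmonic in $\Omega$, and $-\Delta p$ is the point mass $4\pi^2$ at $(z,0)$. Differentiation gives
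\begin{equation}\label{ecr}
\prt\varphi=\bar\xi^2p^2,\qquad \dbar\varphi=\tfrac12\ep p_\ep,\qquad
\varphi_\ep=-2\ep\,\prt p,\qquad\Delta\varphi=-4\,\prt p.
\end{equation}
The last equality holds in the sense of distributions on $\br^4$, and $\varphi$ vanishes at infinity. So $\varphi$ is the Newton potential of $4\prt p$. Evaluating it at $(w,0)$, we get the absolutely convergent representation
\begin{equation}\label{erep}
\int p_q(w)\,\prt p_q(z)\,dq=\frac{\pi^2}{z-w},\qquad z\ne w.
\end{equation}

\subsection{}\label{s14}
Define $d\times d$ matrix functions
$$
U=B^*p_q(N)B,\quad u=B^*\varphi_q(N)B,\quad V=A^*p_q(M)A,\quad v=A^*\varphi_q(M)A.
$$
The functions $U,V$ are positive definite and harmonic in $\Omega$. The pairs $(U,u)$ and $(V,v)$ satisfy the last three equalities in \eqref{ecr}. For $f\in\ch_1$ and $g\in\ch_2$, put
$$
x=B^*p_q(N)f,\quad a=U^{-1}x,\qquad y=(A^*p_q(M)g)^*,\quad b=yV^{-1}.
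$$
Thus $x,a$ are columns, $y,b$ are rows, and $x,y$ are harmonic. Let $P_f=(p_q(N)f,f)$ and $P_g=(p_q(M)g,g)$. Then
\begin{equation}\label{emin}
P_f-(U^{-1}x,x)=\min_{e\in\bc^d}\|p_q(N)^{1/2}(f-Be)\|^2.
\end{equation}
In particular, $|U^{1/2}a|^2\le P_f$. In the same way, $|bV^{1/2}|^2\le P_g$.

Finally, let $S$ be a smooth positive definite matrix function, let $x$ be any harmonic column, and let $r=S^{-1}x$. Differentiating twice, we find
\begin{equation}\label{econv}
\Delta(S^{-1}x,x)=2|S^{1/2}\nabla r|^2-((\Delta S)r,r).
\end{equation}

\section{Some Auxiliary Propositions}\label{s2}

\subsection{}\label{s21}
Fix a smooth function $\theta:\br\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $R\ge2(\|N\|+\|M\|+1)$ and $0<\delta<1/R$, put
$$
\chi=\chi_R\chi_\delta,\qquad\chi_R=\theta(|q|/R),\qquad
\chi_\delta=\theta(\log\ep/\log\delta),\qquad L=\log(1/\delta).
$$
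Then $\chi$ has compact support in $\Omega$. Since $\log\ep$ is harmonic,
$$
|\nabla\chi_\delta|\le \frac{C}{L\ep},\qquad|\Delta\chi_\delta|\le\frac{C}{L^2\ep^2}.
$$
Within the support of $\chi_R$, these derivatives vanish outside the layer
$$
\Gamma=\{|q|\le2R,\ \delta^2\le\ep\le\delta\}.
$$
For $\ep\ge\delta^2$ and $z\in\sigma(N)\cup\sigma(M)$, we have $\int_{|\la|\le2R}p_q(z)\,d\la\le CL$. Hence
\begin{equation}\label{elay}
\int_\Gamma\frac{P_f}{\ep^2}\,dq\le CL^2\|f\|^2,\qquad
\int_\Gamma\frac{dq}{\ep^2}\le CR^2L,
\end{equation}
and the same holds for $P_g$.

\begin{lemma}\label{lsup}
Let $\Phi$ be smooth and superharmonic in $\Omega$, with $0\le\Phi\le P_f$. Then $\int(-\Delta\Phi)\,dq\le C\|f\|^2$.
\end{lemma}

\begin{proof}
We have $\int(-\Delta\Phi)\chi\,dq\le\int P_f|\Delta\chi|\,dq$. The term containing $\Delta\chi_\delta$ is at most $C\|f\|^2$ by \eqref{elay}. For $|q|\ge R$, we have $P_f\le4\|f\|^2/|q|^2$. So the term containing $\Delta\chi_R$ is at most $C\|f\|^2$, and the mixed term tends to zero with $\delta$. Let $\delta\to0$, then $R\to\infty$, and apply Fatou's lemma.
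\end{proof}

\subsection{}
The next lemma is a continuous version of the embedding theorem of \cite{ct}. The family of convex functions and the polynomial extrapolation in its proof are taken from that paper.

\begin{lemma}\label{lemb}
We have $\int|U^{1/2}\nabla a|^2dq\le C\|f\|^2$. Moreover, let $G$ be a smooth matrix function in $\Omega$ with $0\le G\le\ka^2U$ and $-\Delta G=2\nu\ge0$, where $\ka>0$. Then
$$
\int(\nu a,a)\,dq\le C_d\,\ka^2\|f\|^2.
$$
\end{lemma}

\begin{proof}
The first claim follows from \eqref{econv} and Lemma \ref{lsup}, applied to $\Phi=P_f-(U^{-1}x,x)$.

For $0\le s\le1$, put $S_s=U+s\ka^{-2}G$, $a_s=S_s^{-1}x$ and $\Phi_s=P_f-(S_s^{-1}x,x)$. Then $0\le\Phi_s\le P_f$, and $-\Delta\Phi_s\ge2s\ka^{-2}(\nu a_s,a_s)$ by \eqref{econv}. Lemma \ref{lsup} gives
\begin{equation}\label{es}
s\int(\nu a_s,a_s)\,dq\le C\ka^2\|f\|^2.
\end{equation}
Fix $q$. The determinant $D(s)=\det(I+s\ka^{-2}U^{-1}G)$ lies in $[1,2^d]$. By Cramer's rule, $D(s)a_s$ is a polynomial in $s$ of degree less than $d$, equal to $a$ at $s=0$. Every scalar polynomial $P$ of degree less than $d$ satisfies $|P(0)|^2\le C_d\int_0^1s|P(s)|^2ds$. Applying this to the coordinates of $\nu^{1/2}D(s)a_s$, we get
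$$
(\nu a,a)\le C_d\int_0^1s(\nu a_s,a_s)\,ds.
$$
It remains to integrate in $q$ and use \eqref{es}.
\end{proof}

The lemma also holds with $M,A,g,V,b^*$ in place of $N,B,f,U,a$.

\subsection{}
The following use of Schur multipliers is in the spirit of Liaw and Treil \cite{lt}.

\begin{lemma}\label{lnec}
If $X$ is bounded and $XN-MX=K$, then \eqref{ed} holds and $\|X_\rho\|\le2\|X\|$ for all $\rho$.
\end{lemma}

\begin{proof}
Condition \eqref{ed} is immediate from the equation. The function $\rho^2/(|\ga|^2+\rho^2)$ is an average of Gaussians. So it equals $\int e^{i\re(\bar\tau\ga)}dm(\tau)$ for a probability measure $m$ on $\bc$. Put
$$
Y=X-\int e^{-i\re(\bar\tau M)}Xe^{i\re(\bar\tau N)}dm(\tau).
$$
Then $\|Y\|\le2\|X\|$, and
$$
YN-MY=\frac{|\ga|^2}{|\ga|^2+\rho^2}[K]=X_\rho N-MX_\rho.
$$
By the Fuglede--Putnam theorem, $Y-X_\rho=\cp(Y-X_\rho)$ for every partition. By \eqref{ep}, both $\cp X_\rho$ and $\cp Y$ tend to zero with the mesh $t$; for the latter, $\|\cp Y\|\le2\|X\|\int\min(1,t|\tau|)\,dm(\tau)$. Hence $Y=X_\rho$.
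\end{proof}

\subsection{}\label{s24}
Assume \eqref{ed}. We call $\ka>0$ \emph{admissible} if, for some regularization, the weak limits
$$
h_1=\lim Y_nB:\bc^d\to\ch_2,\qquad h_2=\lim A^*Y_n:\ch_1\to\bc^d
$$
exist and, for all $q$ and all $e\in\bc^d$,
\begin{align}
\ep\|V^{1/2}U^{1/2}\|&\le\ka,\label{ea}\\
\|p_q(M)^{1/2}(h_1-Au)e\|&\le\ka|U^{1/2}e|,\label{eg1}\\
\|p_q(N)^{1/2}(h_2+vB^*)^*e\|&\le\ka|V^{1/2}e|.\label{eg2}
\end{align}
For the triangular operator of Theorem \ref{th1}, (LRG) is equivalent to the inequality \eqref{ea}, with some $\ka$, at the points where $\ep=\di(\la,\sigma(T))$. Conditions \eqref{eg1} and \eqref{eg2} supply what it lacks.

\begin{lemma}\label{ltest}
Assume \eqref{ed}. Suppose that, for some regularization, the inequalities {\rm(RK)} hold with a constant $\cc>0$ when their left sides are replaced by $\limsup_n\|Y_nk_q^i(N)f\|$ and $\limsup_n\|Y_n^*k_q^i(M)g\|$. Then $2\cc$ is admissible.
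\end{lemma}

\begin{proof}
We have
$$
1=\ep k_q^0(z)+\eta k_q^1(z)+\ga\varphi_q(z),\qquad
\ga\ep p_q(z)=\ep k_q^2(z)-\eta k_q^0(z).
$$
Multiplying by $r_n/\ga$, we obtain
\begin{align*}
Y_nB-r_n[K]\varphi_q(N)B&=\ep Y_nk_q^0(N)B+(M-\la)Y_nk_q^1(N)B,\\
\ep\,r_n[K]p_q(N)B&=\ep Y_nk_q^2(N)B-(M-\la)Y_nk_q^0(N)B.
\end{align*}
By the first equality, the sequence $Y_nB$ is bounded. Pass to a weakly convergent subsequence. The left sides then tend to $h_1-Au$ and $\ep AU$. Apply $p_q(M)^{1/2}$ to both equalities. Since $\ep p_q(M)^{1/2}$ and $(M-\la)p_q(M)^{1/2}$ are contractions, we get \eqref{eg1} and $\ep|V^{1/2}Ue|\le2\cc|U^{1/2}e|$. The latter is \eqref{ea}.

Similarly, $1=\ep k_q^0(w)+\xi k_q^1(w)-\ga\varphi_q(w)$ gives
$$
A^*Y_n+A^*\varphi_q(M)r_n[K]=\ep A^*k_q^0(M)Y_n+A^*k_q^1(M)Y_n(N-\la).
$$
Taking adjoints and a further subsequence, we get \eqref{eg2}.
\end{proof}

\section{Construction of a Bounded Solution}\label{s3}

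\begin{theorem}\label{thm}
If \eqref{ed} holds and $\ka$ is admissible, then $XN-MX=K$ has a solution with $\|X\|\le C_d\,\ka$.
\end{theorem}

The proof takes up this section.

\subsection{}\label{s31}
Introduce the matrix functions
\begin{gather*}
F_1=A^*p_q(M)h_1,\qquad F_2=h_2\,p_q(N)B,\\
W_1=F_1-Vu,\qquad W_2=F_2+vU,\qquad E=W_1-W_2,\\
Z=\ep\big\langle(\bar\ga/\ga)\,p_q(z)p_q(w)\big\rangle,\qquad Z_0=\ep VU.
\end{gather*}
The functions $F_1,F_2$ are harmonic in $\Omega$. We claim that
\begin{equation}\label{ecoef}
\|V^{-1/2}YU^{-1/2}\|\le C_d\,\ka\qquad\text{for }Y=W_1,\ W_2,\ E,\ Z,\ Z_0.
\end{equation}
Indeed, $W_1=A^*p_q(M)(h_1-Au)$ and $W_2=(h_2+vB^*)p_q(N)B$. So the first three bounds follow from \eqref{eg1} and \eqref{eg2}. The bound for $Z_0$ is \eqref{ea}. Finally, $\bar\ga/\ga$ is unimodular $\mu$-a.e., and therefore
$$
\|V^{-1/2}ZU^{-1/2}\|\le\ep\|p_q(M)^{1/2}Kp_q(N)^{1/2}\|_2=\ep\|V^{1/2}U^{1/2}\|_2\le\sqrt d\,\ka.
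$$

These functions are related by the equalities
\begin{equation}\label{ealg}
E_\ep=2\,\prt Z_0-2\,\dbar Z,\qquad
\ep^{-1}(\ep Z)_\ep=2\big(\prt E+V\prt u+(\prt v)U\big),
\end{equation}
which are proved in the Appendix.

\subsection{}\label{s32}
Given $f$ and $g$, define a vector field $J$ by
$$
J^0=Ea_\ep+2Z\dbar a+2Z_0\prt a,\qquad J^1=-2Z_0a_\ep,\qquad J^2=4E\prt a-2Za_\ep,
$$
and put
$$
\Pi=\Delta(bF_1)\,a+b\,\Delta(F_2a)+2\nabla b\cdot W_1\nabla a-\nabla b\cdot J.
$$
By \eqref{ecoef},
\begin{equation}\label{ej}
|V^{-1/2}J|\le C_d\,\ka|U^{1/2}\nabla a|,\qquad
|bW_1a|\le C_d\,\ka(P_fP_g)^{1/2}.
\end{equation}

\begin{lemma}\label{lbd}
We have $\int|\Pi|\,dq\le C_d\,\ka\|f\|\|g\|$.
\end{lemma}

\begin{proof}
The last two terms of $\Pi$ are at most $C_d\,\ka|(\nabla b)V^{1/2}|\,|U^{1/2}\nabla a|$. They are handled by the first claim of Lemma \ref{lemb}.

Let $\tau=V^{-1}F_1$. The functions $V$, $bV$ and $V\tau$ are harmonic. Hence $(\Delta b)V=-2\nabla b\cdot\nabla V$, and
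$$
\Delta(bF_1)=2\nabla b\cdot V\nabla\tau.
$$
Put $\nu=\sum_{i=1}^4(\prt_i\tau)^*V\prt_i\tau$, where $\prt_i$ are the real partial derivatives. Then
$$
|\Delta(bF_1)a|\le2|(\nabla b)V^{1/2}|\,(\nu a,a)^{1/2}.
$$
Consider $G=h_1^*p_q(M)h_1-F_1^*V^{-1}F_1$. By \eqref{econv}, $-\Delta G=2\nu$. As in \eqref{emin},
$$
(Ge,e)=\min_{e'\in\bc^d}\|p_q(M)^{1/2}(h_1e-Ae')\|^2.
$$
Taking $e'=ue$ and using \eqref{eg1}, we see that $0\le G\le\ka^2U$. Lemma \ref{lemb} and the Cauchy--Schwarz inequality now bound the first term of $\Pi$.

The second term is treated in the same way after taking adjoints. Here $\Delta(F_2a)=2\nabla(F_2U^{-1})\cdot U\nabla a$, and by \eqref{eg2} the matrix $h_2p_q(N)h_2^*-F_2U^{-1}F_2^*$ lies between $0$ and $\ka^2V$.
\end{proof}

As $|q|\to\infty$, the functions $a$ and $b$ have limits $a_\infty$ and $b_\infty$. More precisely, expansion of $p_q$ and $\varphi_q$ gives
\begin{equation}\label{einf}
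bW_1a=\frac{b_\infty A^*h_1a_\infty}{|q|^2}+O(|q|^{-3}),\qquad
|bJ|+|y(\nabla u)a|=O(|q|^{-4});
\end{equation}
we have used that $\nabla a=O(|q|^{-2})$. By \eqref{ej}, $|b_\infty A^*h_1a_\infty|\le C_d\,\ka\|f\|\|g\|$. Thus the sesquilinear form
\begin{equation}\label{edef}
(Xf,g)=b_\infty A^*h_1a_\infty+\frac1{4\pi^2}\int\Pi\,dq
\end{equation}
defines an operator $X$ with $\|X\|\le C_d\,\ka$. We have to show that it solves the equation.

\subsection{}\label{s33}
Here is the main identity.

\begin{lemma}\label{lid}
In $\Omega$,
$$
4y\,\prt x=\Pi-\Delta(bW_1a)+\dv\big(bJ-2y(\nabla u)a\big).
$$
\end{lemma}

\begin{proof}
We have $bW_1=bF_1-yu$, $\Delta y=0$, $\Delta u=-4\prt U$ and $x=Ua$. By the product rule,
\begin{equation}\label{e1}
4y\,\prt x+\Delta(bW_1a)+2\dv\big(y(\nabla u)a\big)
=\Delta(bF_1)a+2\nabla b\cdot W_1\nabla a+b\,\Xi,
\end{equation}
where
$$
\Xi=W_1\Delta a+2(\nabla W_1+V\nabla u)\cdot\nabla a+4VU\prt a.
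$$
Next, $F_2=W_2-vU$ is harmonic, and $U\Delta a+2\nabla U\cdot\nabla a=0$. Therefore
$$
\Delta(F_2a)=W_2\Delta a+2\big(\nabla W_2-(\nabla v)U\big)\cdot\nabla a.
$$
Subtracting, we get
\begin{equation}\label{e2}
\Xi-\Delta(F_2a)=E\Delta a+2\big(\nabla E+V\nabla u+(\nabla v)U\big)\cdot\nabla a+4VU\prt a.
\end{equation}
On the other hand, the mixed second derivatives of $a$ in $\dv J$ that carry $Z$ or $Z_0$ cancel, and
\begin{align*}
\dv J=E\Delta a&+(E_\ep-2\prt Z_0-2\dbar Z)a_\ep\\
&+2\ep^{-1}(\ep Z)_\ep\,\dbar a+\big(2\ep^{-1}(\ep Z_0)_\ep+4\dbar E\big)\prt a.
\end{align*}
Compare this with \eqref{e2}. By \eqref{ecr},
$$
Vu_\ep+v_\ep U=-2\prt Z_0,\qquad V\dbar u+(\dbar v)U=\tfrac12\ep(VU)_\ep.
$$
The first of these relations and the first equality in \eqref{ealg} show that the coefficients of $a_\ep$ agree. The coefficients of $\dbar a$ agree by the second equality in \eqref{ealg}. Both coefficients of $\prt a$ are equal to $4\dbar E+2\ep(VU)_\ep+4VU$.

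Hence $\Xi=\Delta(F_2a)+\dv J$. Substitute this in \eqref{e1} and use $b\dv J=\dv(bJ)-\nabla b\cdot J$.
\end{proof}

\subsection{}\label{s34}
We now identify the kernel of $X$ off the diagonal.

\begin{lemma}\label{lker}
Let $c,c'$ be disjoint compact sets, $f\in\ran E_N(c)$ and $g\in\ran E_M(c')$. Then
$$
(Xf,g)=\iint\frac{(dE_M(w)\,K\,dE_N(z)f,g)}{z-w}.
$$
\end{lemma}

\begin{proof}
The complex measure in this formula is a finite sum of product measures carried by $c\times c'$. The integral of $p_q(w)\prt p_q(z)$ against it is $y\,\prt x$. By \eqref{erep}, the function $y\,\prt x$ is integrable on $\br^4$, and the right side of the formula equals $\pi^{-2}\int y\,\prt x\,dq$.

Multiply the identity of Lemma \ref{lid} by the cutoff $\chi$ of Section \ref{s21} and integrate by parts:
\begin{equation}\label{eparts}
\int(4y\,\prt x-\Pi)\chi\,dq
=-\int bW_1a\,\Delta\chi\,dq-\int\nabla\chi\cdot\big(bJ-2y(\nabla u)a\big)dq.
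\end{equation}
Fix $R$ and let $\delta\to0$. We show that all terms containing a derivative of $\chi_\delta$ tend to zero. The implied constants below do not depend on $\delta$.

Since $c$ and $c'$ are at a positive distance, $\min(P_f,P_g)$ is bounded. So $|bW_1a|\lesssim P_f^{1/2}+P_g^{1/2}$ by \eqref{ej}. The Cauchy--Schwarz inequality and \eqref{elay} give
$$
\int|bW_1a|\,\chi_R|\Delta\chi_\delta|\,dq\lesssim L^{-2}(L^2\cdot L)^{1/2}\to0.
$$
The term with $\nabla\chi_R\cdot\nabla\chi_\delta$ tends to zero, because $bW_1a$ is bounded for $|q|\ge R$.

In the last integral of \eqref{eparts}, $\nabla\chi_\delta$ meets only the $\ep$-component of the field. By \eqref{ecr}, this component is
$$
bJ^0-2yu_\ep a=bJ^0-4bZ_0\prt a+4\ep\,y\,\prt x.
$$
The last summand contributes $O(L^{-1}\int|y\,\prt x|\,dq)\to0$. By \eqref{ecoef}, \eqref{ej} and \eqref{elay}, the other two contribute at most a constant times
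$$
\frac1L\Big(\int_\Gamma\frac{P_g}{\ep^2}\,dq\Big)^{1/2}
\Big(\int_\Gamma|U^{1/2}\nabla a|^2dq\Big)^{1/2}
\lesssim\Big(\int_{\ep\le\delta}|U^{1/2}\nabla a|^2dq\Big)^{1/2}.
$$
This tends to zero by Lemma \ref{lemb}.

Thus \eqref{eparts} holds with $\chi_R$ in place of $\chi$. Now let $R\to\infty$. Since $\int|q|^{-2}\Delta\chi_R\,dq=-4\pi^2$, the estimates \eqref{einf} show that the right side tends to $4\pi^2b_\infty A^*h_1a_\infty$. By \eqref{edef}, $(Xf,g)=\pi^{-2}\int y\,\prt x\,dq$, as required.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm}.}
Let $D=XN-MX-K$. Apply Lemma \ref{lker} to the pairs $(Nf,g)$ and $(f,M^*g)$ and subtract. We get $E_M(c')DE_N(c)=0$ for disjoint compact sets, and then, by regularity, for disjoint Borel sets. Hence $D=\cp D$ for every partition. If its mesh is $t$, then \eqref{ep} gives
$$
\|D\|\le2t\|X\|+\mu\{|\ga|\le t\}^{1/2}.
$$
By \eqref{ed}, the right side tends to zero with $t$. So $D=0$.\hfill$\Box$

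\section{Proofs of the Theorems and a Corollary}\label{s4}

\subsection{}
{\it Proof of Theorem \ref{th1}.}
If $XN-MX=K$, then conjugation by $\begin{bmatrix}I&X\\0&I\end{bmatrix}$ turns $T$ into $M\oplus N$. So ii) implies i).

Conversely, let $STS^{-1}$ be normal. The operator $S|_{\ch_2}$ intertwines $M$ and $STS^{-1}$. By the Fuglede--Putnam theorem, $S\ch_2$ reduces $STS^{-1}$. Hence $\ch_2$ has a closed $T$-invariant complement. This complement is the graph $\{(Xf,f):f\in\ch_1\}$ of a bounded operator, and its invariance means that $MX+K=XN$.

Since $|k_q^i|^2\le p_q$, Lemma \ref{lnec} shows that ii) implies iii), with $\cc\le2\|X\|$. Lemma \ref{ltest} and Theorem \ref{thm} show that iii) implies ii), with $\|X\|\le C_d\,\cc$.\hfill$\Box$

\subsection{}
{\it Proof of Theorem \ref{th2}.}
Let $\{e_j\}$ be the standard basis of $\ell^2$. We first prove that the (RK) property of $\{\psi_j\}$ is equivalent to the boundedness of the map $e_j\mapsto\psi_j$, that is, to the Bessel property. The Bessel property clearly implies (RK).

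Suppose that (RK) holds. Define $N_1e_j=\la_je_j$ and $K_1e_j=K\psi_j$. The operator $K_1$ is bounded and has finite rank. Its range lies in $\ran K$, and the vectors of $\ran K_1^*$ have the form $\{(f,\psi_j)\}_j$ with $f\in\ran K^*$. We apply the results above to $N_1,N,K_1$ in place of $N,M,K$. Since $K_1e_j=(\la_j-N)\psi_j$, condition \eqref{ed} holds.

A bounded sequence of vectors $\phi_j\in\ker(N-\la_j)$ is orthogonal, and hence has the Bessel property. If $K_1=0$, this already proves the claim. Otherwise, let $r_n$ be the indicator of the set $\{z\in\{\la_1,\dots,\la_n\},\ w\ne z\}$. This is a regularization, and
$$
Y_ne_j=\psi_j-E_N(\{\la_j\})\psi_j\quad(j\le n),\qquad Y_ne_j=0\quad(j>n).
$$
The vectors $E_N(\{\la_j\})\psi_j$ have the Bessel property. So (RK) gives the hypothesis of Lemma \ref{ltest}, and Theorem \ref{thm} gives a bounded $X$ with $XN_1-NX=K_1$. The vectors $Xe_j-\psi_j$ are bounded and lie in $\ker(N-\la_j)$. Hence $\{\psi_j\}$ has the Bessel property.

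By completeness of $\{\psi_j\}$, we have $T^*\psi_j'=\bar\la_j\psi_j'$, so the same equivalence applies to $\{\psi'_j\}$. If both sequences have the Bessel property, then $e_j\mapsto\psi_j$ is bounded, bounded below, and has dense range. It is therefore a similarity between $N_1$ and $T$.

Conversely, a similarity between $T$ and a normal operator makes the vectors $\psi_j$ orthogonal. Their norms are bounded above and below, so they form a Riesz basis. Then both sequences have the Bessel property.\hfill$\Box$

\subsection{}
{\it Proof of Theorem \ref{th3}.}
Let $N$ and $M$ be the multiplications by the independent variable on $L^2(\sigma)$ and $L^2(\omega)$, and let $A$ and $B$ embed the constants. Then $d=1$, condition \eqref{ed} holds, $U=\int p_q\,d\sigma$ and $V=\int p_q\,d\omega$. The bound $\mathcal T\le C\sup_\rho\|X_\rho\|$ is trivial for the testing conditions, and follows from Lemma \ref{ltest} for the first condition.

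For the converse, by Theorem \ref{thm} and Lemma \ref{lnec}, it suffices to show that $C\mathcal T$ is admissible. Inequality \eqref{ea} is assumed. Testing on a square that contains both supports, we find weak limits $h_1,h_2$ along a sequence $\rho\to0$. By symmetry, only \eqref{eg1} needs proof.

Fix $q$, and put
$$
s=p_q^{-1/2},\qquad S_k=\{2^k\ep\le s<2^{k+1}\ep\},\qquad\ell_k=2^{k-2}\ep\qquad(k\ge0).
$$
The function $s$ is $1$-Lipschitz. As in \cite{ntv,vo}, we average over grids. The probability that $z$ and $w$ lie in one square of a uniformly shifted grid of side $\ell_k$ is
$$
\Lambda_k(\ga)=(1-|\re\ga|/\ell_k)_+\,(1-|\operatorname{Im}\ga|/\ell_k)_+.
$$
For $w\in S_k$, write $X_\rho\mathbf1=I_\rho+I_\rho'$, where the kernel is multiplied by $\Lambda_k$ in $I_\rho$ and by $1-\Lambda_k$ in $I_\rho'$.

The value $I_\rho(w)$ is the average of $X_\rho\mathbf1_Q(w)$, where $Q$ is the square of the grid containing $w$. Every such square lies in $S_{k-1}\cup S_k\cup S_{k+1}$, with $S_{-1}=\emptyset$. Jensen's inequality and the testing condition give
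$$
\int_{S_k}|I_\rho|^2d\omega\le\mathcal T^2\sigma(S_{k-1}\cup S_k\cup S_{k+1}).
$$
Dividing by $4^k\ep^2$ and summing, we get $\int|I_\rho|^2p_q\,d\omega\le C\mathcal T^2U$.

For $w\in S_k$, we have $|(1-\Lambda_k)/\ga|\le2/\ell_k\le16/s(w)$. Hence $I'_\rho$ converges boundedly to $I'(w)=\int_{z\ne w}(1-\Lambda_k)\ga^{-1}d\sigma(z)$. Moreover,
$$
\Big|\frac{1-\Lambda_k(\ga)}{\ga}-\varphi_q(z)\Big|\le\frac{Cs(w)}{s(z)\,(s(z)+s(w))}.
$$
If $s(z)\le4s(w)$, this follows by estimating the two terms separately. Otherwise $\Lambda_k=0$ and $|\ga|\ge\frac34s(z)$, and the left side equals $|\ep^2+\bar\xi\eta|\,p_q(z)/|\ga|\le s(w)/(s(z)|\ga|)$. Consequently,
\begin{equation}\label{efar}
\int|I'-u|^2p_q\,d\omega\le
C\int\Big(\int\frac{s(z)^{-1}\,d\sigma(z)}{s(z)+s(w)}\Big)^2d\omega(w).
\end{equation}
For $t\ge\ep$, the first condition of the theorem at the point $(\la,t)$ gives
$$
\sigma\{s\le t\}\int_{s\ge t}s^{-2}d\omega\le4\mathcal T^2,
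$$
and the same holds with $\sigma$ and $\omega$ interchanged. Split the inner integral in \eqref{efar} according to whether $s(z)\le s(w)$. By \eqref{eh} and its adjoint form, the right side of \eqref{efar} is at most $C\mathcal T^2\int s^{-2}d\sigma=C\mathcal T^2U$. Together with the bound for $I_\rho$ and weak lower semicontinuity of the norm, this proves \eqref{eg1}.\hfill$\Box$

\subsection{}
We return to operators with finite defects.

\begin{corollary}
Let $\rk(I-T^*T)<\infty$ and $\bd\not\subset\sigma(T)$, where $\bd$ is the open unit disk. Then $T=N+K$, with $N$ unitary and $K$ of finite rank. If the eigenvectors of $T$ are as in Theorem \ref{th2}, then $T$ is similar to a normal operator if and only if they and their biorthogonal vectors have the {\rm(RK)} property.
\end{corollary}

\begin{proof}
For $\la\in\bd$, the operator $T-\la$ is left invertible modulo compact operators. Its index is constant in $\bd$ and vanishes at a regular point. So $T=N|T|$ with $N$ unitary, and $|T|-I$ has finite rank. Apply Theorem \ref{th2}.
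\end{proof}

In contrast with \cite{ku2}, the operator is not assumed to be similar to a contraction, or even power bounded.

Some questions remain. Our tests do not cover an operator $N+K$ that has continuous spectrum and is not given in triangular form. For such an operator one must first construct a candidate normal model. We do not know the true growth of $C_d$, or whether testing on squares suffices for matrix measures. Finally, Lemma \ref{lid} uses the special form of the Cauchy kernel, and we do not know whether it has an analogue for Riesz transforms.

\section*{Appendix}

We prove \eqref{ealg}. Put $\alpha=|\xi|^2+\ep^2$, $\beta=|\eta|^2+\ep^2$ and $\Theta=\bar\xi\eta-\xi\bar\eta$. The function $(p_q(w)-p_q(z))/\ga$ is bounded, and
$$
F_1-F_2=\lim_n\Big\langle r_n\frac{p_q(w)-p_q(z)}\ga\Big\rangle
=\Big\langle\frac{|\xi|^2-|\eta|^2}{\ga\alpha\beta}\Big\rangle.
$$
Since $|\xi|^2-|\eta|^2-\ga(\bar\xi+\bar\eta)=\Theta$, we have
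$$
E=\Big\langle\frac{\Theta}{\ga\alpha\beta}\Big\rangle,\qquad
Z=\Big\langle\frac{\ep\bar\ga}{\ga\alpha\beta}\Big\rangle,\qquad
Z_0=\Big\langle\frac{\ep}{\alpha\beta}\Big\rangle.
$$
Here $\ga$ does not depend on $q$, and $\Theta/\ga=\xi\bar\ga/\ga-\bar\xi$. So we may differentiate under the brackets. We have $\prt\Theta=-\bar\ga$, and the derivatives $\prt$, $\dbar$, $\prt_\ep$ of $1/(\alpha\beta)$ are
$$
\frac{\bar\xi\beta+\bar\eta\alpha}{\alpha^2\beta^2},\qquad
\frac{\xi\beta+\eta\alpha}{\alpha^2\beta^2},\qquad
-\frac{2\ep(\alpha+\beta)}{\alpha^2\beta^2}.
$$

After multiplication of the kernels by $\ga\alpha^2\beta^2/(2\ep)$, the first equality in \eqref{ealg} becomes
$$
-(\alpha+\beta)\Theta=\beta(\ga\bar\xi-\bar\ga\xi)+\alpha(\ga\bar\eta-\bar\ga\eta).
$$
Both brackets on the right are equal to $-\Theta$.

After multiplication of the kernels by $\ga\alpha^2\beta^2/2$, the second equality becomes
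$$
\bar\ga\big(\alpha\beta-\ep^2(\alpha+\beta)\big)
=-\bar\ga\alpha\beta+\beta\bar\xi(\Theta+\ga\bar\xi)+\alpha\bar\eta(\Theta+\ga\bar\eta).
$$
We have $\Theta+\ga\bar\xi=\bar\ga\xi$ and $\Theta+\ga\bar\eta=\bar\ga\eta$. So the right side is $\bar\ga(-\alpha\beta+\beta|\xi|^2+\alpha|\eta|^2)$, which equals the left side.\hfill$\Box$

\end{document}
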